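\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\e}{\epsilon}
\newcommand{\Sr}{\mathcal S}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\hp}{\hat\psi}
\newcommand{\su}{\mathfrak{su}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}

\title{On the Uniform Stability of K\"ahler-Einstein Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that compact K\"ahler-Einstein metrics with nonpositive scalar curvature are stable in a $C^0$ neighborhood whose size depends only on the dimension. In the negative case, a metric in this neighborhood whose scalar curvature is at least that of the K\"ahler-Einstein metric has at least its volume, and equality forces it to be K\"ahler-Einstein. In the Ricci flat case, a metric in this neighborhood with nonnegative scalar curvature is again Ricci flat and K\"ahler. The analogous statement holds for metrics with a parallel spinor. Nothing is assumed about the sectional curvature, the diameter, the volume or the complex deformations.
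\end{abstract}

\section{Introduction}

A lower bound for the scalar curvature $S_g$ usually says nothing about the volume. Complex surfaces are a well known exception. Using the Seiberg-Witten equations, LeBrun \cite{Le95,Le96} proved that if $(M,g_0)$ is a compact K\"ahler-Einstein surface with negative scalar curvature, then
\begin{equation}\label{comp}
S_g\ge S_{g_0}\quad\Longrightarrow\quad \Vol(M,g)\ge\Vol(M,g_0)
\end{equation}
for every Riemannian metric $g$ on $M$. In higher dimensions this fails. Every smooth hypersurface in $\mathbb{CP}^4$, for instance, carries a metric of positive scalar curvature \cite{GL}; see also \cite{Pe}. The problem is to understand how much of (\ref{comp}) survives.

Dai, Wang and Wei \cite{DWW2} proved (\ref{comp}) for $g$ in some neighborhood of $g_0$ in the smooth topology, assuming that all infinitesimal complex deformations are integrable. They had shown earlier \cite{DWW1} that a metric with a parallel spinor has a neighborhood containing no metric of positive scalar curvature. The underlying linear theory goes back to Koiso \cite{Ko} and M. Wang \cite{Wa}. Related local results are in \cite{BCG,Yu,DK}, higher order Einstein deformations are studied in \cite{NS,Na}, and \cite{SS} is a recent survey.

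These local theorems are perturbative. The neighborhood they provide depends on the curvature of $g_0$ and on the first nonzero eigenvalue of the linearized Einstein operator. So there is no control on its size when $g_0$ degenerates or when $M$ varies. Here we prove that stability holds in a neighborhood of definite size, defined without any derivatives of the metric.

All manifolds are smooth, compact, connected and without boundary, of real dimension $n\ge3$. Two smooth metrics are called \emph{$\e$-close} if $e^{-\e}g_0\le g\le e^{\e}g_0$.

\begin{theo}\label{main}
There is a constant $\e_n>0$, depending only on $n$, with the following property. Let $(M^n,g_0)$ be K\"ahler-Einstein with negative scalar curvature. If $g$ is $\e_n$-close to $g_0$ and $S_g\ge S_{g_0}$, then
\[
\Vol(M,g)\ge\Vol(M,g_0).
\]
Equality holds if and only if $g$ is K\"ahler-Einstein, for some complex structure, with $S_g=S_{g_0}$.
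\end{theo}

Here and below $\e_n$ may be decreased finitely many times. The scale invariant form of the theorem is the following.

\begin{coro}\label{yam}
For $g_0$ as above, every metric $g$ which is $\e_n$-close to $g_0$ satisfies
\[
(\min_M S_g)\,\Vol(M,g)^{2/n}\le S_{g_0}\Vol(M,g_0)^{2/n}.
\]
In particular $g_0$ maximizes the Yamabe functional among the metrics of constant scalar curvature which are $\e_n$-close to it.
\end{coro}

The point of these statements is that $\e_n$ is independent of $(M,g_0)$. They also show that the integrability assumption in \cite{DWW2} is not needed, which was asked there.

For Ricci flat metrics we obtain a rigidity theorem.

\begin{theo}\label{flat}
Let $g$ be $\e_n$-close to $g_0$ and suppose $S_g\ge0$.
\begin{enumerate}
\item If $g_0$ has a nonzero parallel spinor, then so does $g$.
\item If $g_0$ is Ricci flat and K\"ahler, then so is $g$.
\end{enumerate}
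\end{theo}

Simply connected Calabi-Yau threefolds and $G_2$ manifolds do carry metrics of positive scalar curvature \cite{GL}, so no topological obstruction can explain Theorem \ref{flat}. It says that such metrics keep a universal distance from every metric of special holonomy, however degenerate. The same is true of Ricci flat metrics without parallel spinors, should any exist on these manifolds.

Our method also applies to K\"ahler metrics which are not Einstein.

\begin{theo}\label{kahler}
Let $(M^n,g_0)$ be K\"ahler and let $g$ be $\e$-close to $g_0$, with $\e\le\e_n$. Then
\[
\min_M\,(S_g-S_{g_0})\le C_n\,\e\,\max_M|\Ric_{g_0}|.
\]
\end{theo}

Gromov \cite{Gr} and Bamler \cite{Ba} proved that lower bounds for the scalar curvature pass to $C^0$ limits. When the limit is K\"ahler, Theorem \ref{kahler} gives a linear rate which involves only the Ricci curvature.

As in \cite{DWW2}, we start from the parallel spin$^c$ spinor $\psi_0$ of $g_0$. Its covariant derivative with respect to $g$ is not controlled at all. However, its square is a differential form which is uniformly close to a closed form and to a coclosed form. We use this to smooth $\psi_0$ at larger and larger length scales, alternating a resolvent of the Dirac operator with a pointwise normalization. The scheme resembles the threshold dynamics of \cite{MBO}. A weighted Bochner formula shows that the errors do not accumulate. In the Ricci flat case the scale can be sent to infinity, and a parallel spinor results.

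In the negative case the smoothing stops at unit scale. From there we solve an elliptic system modelled on the Seiberg-Witten equations \cite{Wi,Ta}, and compare volumes in the spirit of LeBrun's argument.

Section 2 contains the linear estimates. The smoothing is carried out in Section 3, where Theorems \ref{flat} and \ref{kahler} are proved. Section 4 proves Theorem \ref{main} and Corollary \ref{yam}. The last section has examples and a question.

\section{Spin$^c$ spinors and a weighted Bochner type formula}

Let $(M,g)$ have even dimension $n=2m$ and a spin$^c$ structure; see \cite{LM} for background. We fix a unitary connection on the determinant line bundle $L$, with curvature $i\varrho$. For a spin structure we take the trivial connection. Let $\Sr=\Sr^+\oplus\Sr^-$ be the spinor bundle. We regard it as a real vector bundle, and $\lp\,,\rp$ is the real part of the Hermitian product. The Dirac operator satisfies the Lichnerowicz formula
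\begin{equation}\label{lich}
D^2=\nabla^*\nabla+\W,\qquad \W=\frac{S_g}{4}+\frac i2\,\varrho\,\cdot .
\end{equation}
Throughout, $\{e_j\}$ is a local orthonormal frame, $\Delta=-d^*d$ on functions, and $\|\cdot\|$ is the $L^2$ norm. The letters $C,c$ denote positive constants depending only on $n$.

For a smooth unit spinor $\psi_0$, let $\Pi\psi=\lp\psi,\psi_0\rp\psi_0$ be the projection onto the real line it spans. Put $\Pi^\perp=1-\Pi$ and $\Theta=\sum_je_j\cdot\nabla_j\Pi$, so that
\begin{equation}\label{DPi}
D(\Pi\psi)=\Theta\psi+\sum_je_j\cdot\Pi\nabla_j\psi .
\end{equation}

\begin{defn}
The unit spinor $\psi_0$ is \emph{weakly $\e$-parallel} if for all smooth spinors $\psi,\phi$,
\begin{equation}\label{weak}
\Big|\int_M\lp\Theta\psi,\phi\rp\Big|\le\e\int_M\big(|\psi||\nabla\phi|+|\nabla\psi||\phi|\big).
\end{equation}
\end{defn}

This condition is invariant under scaling of the metric. To verify it we view $\Pi$ as a differential form. The complex linear endomorphisms of $\Sr$ are the Clifford multiplications by complex forms. The antilinear ones are obtained by composing with charge conjugation, which is a parallel antilinear isomorphism $\Sr\to\Sr\otimes L^{-1}$. Hence there is a parallel isomorphism
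\begin{equation}\label{forms}
{\rm End}_{\mathbb R}(\Sr)\cong\Lambda^*T^*M\otimes_{\mathbb R}(\mathbb C\oplus L).
\end{equation}
Under it $\Theta=(d+d^*)\Pi$, where $d$ is coupled to the connection of $L$.

Given two metrics $g_0,g$, we identify their orthonormal frames by the positive symmetric endomorphism $b$ with $g(b\cdot,b\cdot)=g_0$. This identifies their spinor bundles isometrically. The connection on $L$ is kept fixed.

\begin{lem}\label{closed}
Let $\e\le1$. If there are smooth forms $\alpha,\beta$ with $d\alpha=0$, $d^*\beta=0$ and $|\Pi-\alpha|,|\Pi-\beta|\le\e$, then $\psi_0$ is weakly $C\e$-parallel. In particular, if $\psi_0$ is parallel for $g_0$ and $g$ is $\e$-close to $g_0$, then $\psi_0$ is weakly $C\e$-parallel for $g$.
\end{lem}

\begin{proof}
We have $\Theta=d(\Pi-\alpha)+d^*(\Pi-\beta)$. Pair this with the endomorphism $\lp\cdot,\psi\rp\phi$ and integrate by parts to get (\ref{weak}).

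For the second statement let $\alpha$ be the form corresponding to $\Pi$ under (\ref{forms}) for the metric $g_0$. It is $g_0$-parallel, so $\alpha$ and $*_0\alpha$ are closed. Put $\beta=*^{-1}*_0\alpha$. The form corresponding to $\Pi$ for $g$ is $(b^{-1})^*\alpha$, which differs from $\alpha$ and from $\beta$ by at most $C\e$.
\end{proof}

Next we introduce norms adapted to a length scale $r>0$. The operator $R_r=(1-r^2\Delta)^{-1}$ on functions is self-adjoint, preserves positivity and fixes constants. For a bounded measurable function or section $u$ put
\[
[u]_r=\sup_M\big(R_r|u|^2\big)^{1/2}.
\]
This is a norm, $[u]_r\le\|u\|_\infty$, and $\|u\|^2\le[u]_r^2\Vol(M)$. For $\lambda\ge1$ the resolvent identity reads
\begin{equation}\label{res}
R_{\lambda r}=\lambda^{-2}R_r+(1-\lambda^{-2})R_{\lambda r}R_r .
\end{equation}
It implies, for $h\ge0$,
\begin{equation}\label{scale}
\lambda^{-1}[u]_r\le[u]_{\lambda r}\le[u]_r,\qquad
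\sup R_{\lambda r}h\le\lambda^{-2}\sup R_rh+\sup R_r^2h .
\end{equation}
We also have, for every function $y\in H^1$,
\begin{equation}\label{form}
\int_M|u|^2y^2\le[u]_1^2\int_M\big(|\nabla y|^2+y^2\big).
\end{equation}
Indeed, let $U=R_1(|u|^2+\kappa)$ with $\kappa>0$. Expanding $\int|\nabla y-y\nabla\log U|^2\ge0$ gives $\int(|\nabla y|^2+y^2)\ge\int y^2(1-\Delta)U/U$. Now let $\kappa\to0$.

By a \emph{weight} we mean a function $w=R_1\mu$, with $\mu$ smooth, positive and of integral one. Then $w>0$, $\Delta w\le w$ and $[u]_1^2=\sup_w\int w|u|^2$. Given a weight, write
\[
\|\phi\|_*^2=\int_Mw^{-1}|\phi|^2,\qquad N(\phi)=\|\phi\|_*+\|D\phi\|_* .
\]
Finally let $G_r=(1+r^2D^2)^{-1}$. The constants in the next two lemmas do not depend on the geometry of $M$.

\begin{lem}\label{bochner}
Suppose $\W\ge-\frac14$. Then for every weight,
\[
\|\nabla\phi\|_*\le CN(\phi),\qquad \|u\phi\|_*\le C[u]_1N(\phi),\qquad N(DG_1\eta)\le C\|\eta\|_* .
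\]
\end{lem}

\begin{proof}
Put $\check\phi=\phi/w$. By (\ref{lich}),
\begin{equation}\label{wb}
\begin{split}
\int\lp D\phi,D\check\phi\rp&=\int\Big(w|\nabla\check\phi|^2-\tfrac12\Delta w\,|\check\phi|^2+w\lp\W\check\phi,\check\phi\rp\Big)\\
&\ge\int w|\nabla\check\phi|^2-\tfrac34\|\phi\|_*^2 .
\end{split}
\end{equation}
Since $|D\check\phi|\le\sqrt n|\nabla\check\phi|$, this gives $\int w|\nabla\check\phi|^2\le CN(\phi)^2$. Moreover
\[
|\nabla w||\check\phi|=|\nabla w\cdot\check\phi|=|D\phi-wD\check\phi|.
\]
Hence $\big\||\nabla\log w|\,\phi\big\|_*\le CN(\phi)$, and then $\|\nabla\phi\|_*\le CN(\phi)$. The second inequality follows from (\ref{form}) with $y=w^{-1/2}|\phi|$.

Let $\sigma=G_1\eta$. By (\ref{wb}), $\int\lp\eta,\check\sigma\rp\ge\frac14\|\sigma\|_*^2$. So $\|\sigma\|_*\le4\|\eta\|_*$, and $\phi=D\sigma$ satisfies $\|D\phi\|_*=\|\eta-\sigma\|_*\le5\|\eta\|_*$. Finally $\|\phi\|_*^2=\int\lp\sigma,D\check\phi\rp\le C\|\sigma\|_*N(\phi)$. This gives the third inequality.
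\end{proof}

\begin{lem}\label{linear}
Suppose $\W\ge-\frac14$.
\begin{enumerate}
\item If $u,u_k,u_k'$ are nonnegative bounded functions such that
\[
\Big|\int\lp D\xi,\phi\rp\Big|\le\int u|\nabla\phi|+\sum_k\int u_ku_k'|\phi|
\]
for all $\phi$, then $[\xi-G_1\xi]_1\le C\big([u]_1+\sum_k[u_k]_1[u_k']_1\big)$.
\item $[DG_1\eta]_1\le C[\eta]_1$, and $|G_1\eta|\le\frac43R_{2/\sqrt3}|\eta|\le\frac43[\eta]_1$ pointwise.
\item $\|DG_1\eta\|_\infty\le C[\eta]_1^{3/4}\|\eta\|_\infty^{1/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $\chi=\xi-G_1\xi=D^2G_1\xi$ we have $\int w|\chi|^2=\int\lp D\xi,\phi\rp$ with $\phi=DG_1(w\chi)$. By Lemma \ref{bochner}, $N(\phi)^2\le C\int w|\chi|^2$. The Cauchy-Schwarz inequality and the same lemma give
\[
\int u|\nabla\phi|\le C[u]_1N(\phi),\qquad \int u_ku_k'|\phi|\le C[u_k]_1[u_k']_1N(\phi).
\]
Now take the supremum over $w$.

(2) For $\chi=DG_1\eta$ we have $\int w|\chi|^2=\int\lp\eta,DG_1(w\chi)\rp$, and the first estimate follows in the same way. The second follows from Kato's inequality $(\frac34-\Delta)|G_1\eta|\le|\eta|$ and (\ref{scale}).

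(3) For $r\le1$ we may apply (2) to the metric $r^{-2}g$. With (\ref{scale}) this gives
\[
\|rDG_r^2\eta\|_\infty\le C[\eta]_r\le Cr^{-3/4}[\eta]_1^{3/4}\|\eta\|_\infty^{1/4}.
\]
Integrate, using $G_1=\int_0^12rG_r^2\,dr$.
\end{proof}

\section{Uniform stability of Ricci flat metrics}

The following proposition is the basis of all our results. It produces a good approximation to $\pm\psi_0$ at every scale allowed by the lower bound for $\W$.

\begin{prop}\label{smooth}
There are $\e_0,C_0>0$, depending only on $n$, with the following property. Let $\psi_0$ be weakly $\e$-parallel with $0<\e\le\e_0$, and put $\delta=C_0\e$. Suppose that for some constant $K\ge0$,
\begin{equation}\label{lower}
\W+\K\ge0,\qquad\mbox{where }\ \K=K(\e+\Pi^\perp).
\end{equation}
Then for every $r>0$ with $Kr^2\le\frac18$ there is a smooth spinor $\xi=\Pi\xi$ with $|\xi|\le1$, such that $\psi=\big(1+r^2(D^2+\K)\big)^{-1}\xi$ satisfies
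\begin{equation}\label{good}
\sup R_r(1-|\xi|^2)\le3\delta^2,\qquad[\xi-\psi]_r\le\delta .
\end{equation}
Moreover
\begin{equation}\label{conseq}
|\psi|\le1,\qquad[\dist(\psi,\{\pm\psi_0\})]_r\le3\delta,\qquad r^2\sup R_r^2|\nabla\psi|^2\le2\delta .
\end{equation}
\end{prop}

\begin{proof}
Call $r$ good if there is a $\xi$ as in the statement for which (\ref{good}) holds. All sufficiently small $r$ are good, with $\xi=\psi_0$. We will fix $t\le\frac1{10}$ depending only on $n$, and take $\e_0$ so small that $\delta\le t^5$. Put $\lambda=t^{-2}$. It suffices to show that if $r$ is good, then (\ref{conseq}) holds, and $s=\lambda r$ is good provided $Ks^2\le\frac18$.

\medskip
\noindent\emph{Step 1: estimates at scale $r$.} Let $\chi=\xi-\psi$. By (\ref{lich}) and (\ref{lower}),
\[
\tfrac12r^2\Delta|\psi|^2\ge r^2|\nabla\psi|^2-\lp\chi,\psi\rp .
\]
The maximum principle gives $|\psi|\le1$. Put $u=1-|\psi|^2$. Since $2\lp\chi,\psi\rp=|\xi|^2-|\psi|^2-|\chi|^2\le u$, we get
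\begin{equation}\label{super}
(1-r^2\Delta)u\ge2r^2|\nabla\psi|^2,\qquad\mbox{hence}\quad r^2R_r|\nabla\psi|^2\le u/2 .
\end{equation}
Also $u\le1-|\xi|^2+2|\chi|$, so $\sup R_ru\le3\delta$. As $\dist(\psi,\{\pm\psi_0\})\le|\chi|+1-|\xi|$ and $(1-|\xi|)^2\le1-|\xi|^2$, we obtain (\ref{conseq}).

Let $Z=\{u>t\}$. The function $\beta(u)=tu/(t+u)$ is concave and satisfies $u\beta'\le\beta\le t$, with $\beta'\ge\frac14$ on $[0,t]$. So (\ref{super}) gives $(1-r^2\Delta)\beta(u)\ge\frac12r^2|\nabla\psi|^21_{M\setminus Z}$. Therefore
\begin{equation}\label{trunc}
r^2R_r\big(|\nabla\psi|^21_{M\setminus Z}\big)\le2t .
\end{equation}
On $Z$ we have $1-|\xi|^2>t/2$ or $|\chi|>t/4$. Hence $z:=\sup R_r1_Z\le22\delta^2/t^2$. We claim that
\begin{equation}\label{hit}
R_r1_Z\le zu/t .
\end{equation}
This is clear on $\overline Z$. Off $\overline Z$ the left side is annihilated by $1-r^2\Delta$, while the right side is a supersolution. So (\ref{hit}) follows from the maximum principle.

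\medskip
\noindent\emph{Step 2: passing to scale $s$.} Apply the last inequality of (\ref{scale}) to (\ref{super}), (\ref{trunc}) and (\ref{hit}). Since $\lambda^2\delta\le t$, we find
\begin{equation}\label{gain}
\begin{gathered}
{}[s\nabla\psi]_s^2\le\tfrac12+2\lambda^2\delta\le1,\qquad
[s\nabla\psi\,1_{M\setminus Z}]_s^2\le2t+2\lambda^2\delta\le4t,\\
{}[1_Z]_s^2\le(\lambda^{-2}+3\delta/t)\,z\le88t^2\delta^2 .
\end{gathered}
\end{equation}
Also $[\chi]_s\le\delta$. We now rescale the metric so that $s=1$. Then $K\le\frac18$ and $\W\ge-\frac14$.

\medskip
\noindent\emph{Step 3: the new spinor.} Fix a smooth function $h\ge0$ with $h(x)\sqrt x\le1$ for $x\ge0$, with equality for $x\ge\frac12$. Define
\[
\tilde\psi=h(|\psi|^2)\psi,\qquad\xi'=\Pi\tilde\psi .
\]
Then $|\tilde\psi|\le1$ and $|\nabla\tilde\psi|\le C|\nabla\psi|$. Near $M\setminus Z$ the spinor $\tilde\psi$ has unit length. On $M\setminus Z$ we have $|\Pi^\perp\tilde\psi|^2\le2|\chi|^2$, because $\Pi^\perp\psi=-\Pi^\perp\chi$. Thus $1-|\xi'|^2\le2|\chi|^2+1_Z$, and (\ref{gain}) gives the first inequality in (\ref{good}) for $\xi'$.

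On $M\setminus Z$ the derivative $\nabla_j\tilde\psi$ is orthogonal to $\tilde\psi$, so
\[
|\Pi\nabla_j\tilde\psi|=\big|\big\lp\nabla_j\tilde\psi,\ \psi_0-\lp\psi_0,\tilde\psi\rp\tilde\psi\big\rp\big|\le|\Pi^\perp\tilde\psi||\nabla_j\tilde\psi|\le C|\chi||\nabla\psi| .
\]
By (\ref{DPi}) and (\ref{weak}), for all $\phi$,
\[
\Big|\int\lp D\xi',\phi\rp\Big|\le\e\int|\nabla\phi|+C\int\big(\e+|\chi|1_{M\setminus Z}+1_Z\big)|\nabla\psi||\phi| .
\]
Lemma \ref{linear}(1) and (\ref{gain}) now give $[\xi'-G_1\xi']_1\le C(\e+\sqrt t\,\delta)$.

Let $\psi'=(1+D^2+\K)^{-1}\xi'$ and $\chi'=\xi'-\psi'$. Then $\chi'=\xi'-G_1\xi'+G_1\K\psi'$. As in Step 1, $|\psi'|\le1$, so $|\K\psi'|\le\frac18(\e+|\chi'|)$. By Lemma \ref{linear}(2),
\[
[\chi']_1\le C_1(\e+\sqrt t\,\delta),
\]
with $C_1$ independent of $t$ and $C_0$. Choose $t$ with $C_1\sqrt t\le\frac12$, then $C_0=2C_1$, and then $\e_0$. This gives $[\chi']_1\le\delta$, so $s$ is good.
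\end{proof}

When $K=0$ there is no restriction on $r$. We obtain an existence theorem in which no background metric appears.

\begin{theo}\label{parallel}
Suppose that the connection on $L$ is flat, that $S_g\ge0$, and that $\psi_0$ is weakly $\e$-parallel with $0<\e\le\e_0$. Then there is a nonzero parallel spinor $\psi$ with $\|\dist(\psi,\{\pm\psi_0\})\|\le C\e\Vol(M)^{1/2}$.
\end{theo}

\begin{proof}
Apply Proposition \ref{smooth} with $K=0$, and call the resulting spinors $\psi_r=G_r\xi_r$. As $|\xi_r|\le1$, the component of $\psi_r$ orthogonal to $\ker D$ tends to zero in $L^2$ when $r\to\infty$. So a subsequence converges in $L^2$ to some $\psi\in\ker D$, which is parallel by (\ref{lich}). By (\ref{conseq}), $\|\dist(\psi,\{\pm\psi_0\})\|\le3\delta\Vol(M)^{1/2}$. Since $3\delta<1$, we have $\psi\ne0$.
\end{proof}

We recall the K\"ahler case. If $(M,g_0)$ has K\"ahler form $\omega_0$ and Ricci form $\rho_0$, its canonical spin$^c$ structure has $L=K_M^{-1}$, $\varrho=-\rho_0$ and $\Sr=\bigoplus_q\Lambda^{0,q}$. The spinor $\psi_0=1\in\Lambda^{0,0}$ is parallel. For the metric $g_0$, Clifford multiplication by $i\omega_0$ acts as $m-2q$ on $\Lambda^{0,q}$. For any metric and any spinor $\psi$, define a real $2$-form $\omega_\psi$ by
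\[
\lp\omega_\psi,B\rp=\lp iB\cdot\psi,\psi\rp\qquad(B\in\Lambda^2).
\]
For the metric $g_0$ we have $\omega_{\psi_0}=\omega_0$.

\begin{proof}[Proof of Theorem \ref{flat}]
In even dimensions, (1) follows from Lemma \ref{closed} and Theorem \ref{parallel}. In odd dimensions apply this to $M\times S^1$ with the product metrics, and restrict the parallel spinor to $M$.

For (2) use the canonical spin$^c$ structure, whose determinant line is flat. Theorem \ref{parallel} gives a $g$-parallel spinor $\psi$. Locally it is an ordinary parallel spinor, so $g$ is Ricci flat. The form $\omega_\psi$ is $g$-parallel and $\|\omega_\psi-\omega_0\|\le C\e_n\Vol(M)^{1/2}$. So $\omega_\psi$ is nondegenerate at some point, hence everywhere. Its polar decomposition gives a parallel orthogonal complex structure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kahler}]
The Ricci flat case follows from Theorem \ref{flat}. So we may assume that $\max|\Ric_{g_0}|=1$ and $\kappa=\min(S_g-S_{g_0})>0$. The endomorphism $\W_0$ in (\ref{lich}) for $g_0$ is symmetric, bounded by $C$, and annihilates $\psi_0$. Hence
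\begin{equation}\label{WK}
\W=\tfrac14(S_g-S_{g_0})+\W_0+O(\e)\ge\tfrac14(S_g-S_{g_0})-C(\e+\Pi^\perp).
\end{equation}
Thus Proposition \ref{smooth} applies with $K$ and $r$ depending only on $n$. The resulting spinor satisfies $r^2\|D\psi\|^2\le\int\lp\xi-\psi,\psi\rp\le C\e\Vol(M)$. It also satisfies $\|\Pi^\perp\psi\|^2\le C\e^2\Vol(M)$ and $\|\psi\|^2\ge\frac12\Vol(M)$. Since $\int\lp\W\psi,\psi\rp\le\|D\psi\|^2$, we conclude that $\kappa\le C\e$.
\end{proof}

\section{Uniform stability of negative K\"ahler-Einstein metrics}

In this section $\Ric_{g_0}=-g_0$, so that $\varrho=\omega_0$. The metric $g$ is $\e$-close to $g_0$ and has $S_g\ge-2m$, and $\e>0$ is small in terms of $n$. Operators and norms refer to $g$ unless marked with a subscript $0$. The endomorphism $\W_0$ acts as $-q$ on $\Lambda^{0,q}$.

By (\ref{WK}), Proposition \ref{smooth} applies at a scale $r$ depending only on $n$, with $r^2\W\ge-\frac14$. We fix this scale and write $G=G_r$ and $[\,\cdot\,]=[\,\cdot\,]_r$. This norm is comparable to $[\,\cdot\,]_1$, and Lemma \ref{linear} applies after rescaling. Let $\psi_1$ be the spinor given by the proposition. It is a section of $\Sr^+$. With $p_1=\dist(\psi_1,\{\pm\psi_0\})$ we have
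\begin{equation}\label{psi1}
|\psi_1|\le1,\qquad[p_1]\le C\e,\qquad\|D\psi_1\|_\infty\le C\sqrt\e .
\end{equation}
To see the last bound, note that $r^2D^2\psi_1=\xi-\psi_1-r^2\K\psi_1$ is bounded by $C$ and has $[\,\cdot\,]$ norm at most $C\e$. Write
\[
D\psi_1=G^2D\psi_1+(1+G)DG(r^2D^2\psi_1).
\]
The second term is $O(\e^{3/4})$ by Lemma \ref{linear}. The first is at most $C(\sup R_r^2|\nabla\psi_1|^2)^{1/2}\le C\sqrt\e$, by Lemma \ref{linear}(2), (\ref{res}) and (\ref{conseq}).

Let $\U\subset\Sr^+$ be the bundle of unit pure spinors, that is, the fibrewise ${\rm Spin}^c$ orbit of $\psi_0$. Each $\hp\in\U$ determines an orthogonal complex structure which induces the given orientation and has Hermitian form $\omega=\omega_{\hp}$. It also determines a splitting $\Sr=\bigoplus\Lambda^{0,q}_{\hp}$, with $i\omega\cdot=m-2q$ on the summands. We use the following standard facts.
\begin{itemize}
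\item The spinors $ie_j\cdot\hp$ form a real orthonormal basis of $\Lambda^{0,1}_{\hp}$.
\item The tangent space to the fibre of $\U$ is $\mathbb Ri\hp\oplus\Lambda^{0,2}_{\hp}$. Its normal space in $\Sr^+$ is $\mathbb R\hp\oplus\Lambda^{0,4}_{\hp}\oplus\Lambda^{0,6}_{\hp}\oplus\cdots$.
\item For a real $2$-form $B$ we have $iB\cdot\hp\in\lp B,\omega\rp\hp+\Lambda^{0,2}_{\hp}$. The kernel of $B\mapsto B\cdot\hp$ is the space $\su(\omega)$ of primitive $(1,1)$-forms.
\end{itemize}

Fix a small $t_0>0$ and a smooth ${\rm Spin}^c$-equivariant map $\psi\mapsto\hp$ of $\Sr^+$ into its closed unit ball, equal to the nearest point projection onto $\U$ where $\dist(\psi,\U)\le2t_0$. Given sections $\psi$ of $\Sr^+$ and $\phi$ of $\Sr^-$, define a real $1$-form $a$, an endomorphism $P$ of $\Sr^-$, and spinors $\zeta,\nu$ by
\[
a(e_j)=-2\lp\phi,ie_j\cdot\hp\rp,\qquad P\phi=-\tfrac i2a\cdot\hp,\qquad\zeta=\phi-P\phi,\qquad\nu=\psi-\hp .
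\]
We have $0\le P\le1$, and $P$ is the projection onto $\Lambda^{0,1}_{\hp}$ where $\hp\in\U$. Consider the system
\begin{align}
D\psi&=\phi+m\zeta,\label{eq1}\\
D\phi&=\tfrac12(i\omega_0\cdot\hp-m\hp)-2\nu-2\lp\psi,i\psi_1\rp i\hp+\tfrac14|a|^2\hp .\label{eq2}
\end{align}
It is a determined substitute for the Seiberg-Witten equations for $\psi$ and the connection $\nabla+\frac i2a$, which are overdetermined when $m\ge3$. The term containing $\psi_1$ fixes the gauge.

\begin{lem}\label{exist}
The system {\rm(\ref{eq1}), (\ref{eq2})} has a smooth solution with $\|\psi-\psi_1\|_\infty+\|\phi\|_\infty\le C\sqrt\e$.
\end{lem}

\begin{proof}
Write the system as $D\psi=\frac12A\phi$ and $D\phi=2(\xi-\psi)$, where now
\[
A=2+2m(1-P),\qquad
\xi=\hp+\tfrac14(i\omega_0\cdot\hp-m\hp)-\lp\psi,i\psi_1\rp i\hp+\tfrac18|a|^2\hp .
\]
Let $\mathcal B$ be the set of continuous pairs with $\|\psi-\psi_1\|_\infty+\|\phi\|_\infty\le\delta_1$, where $\delta_1$ is small. For $(\psi,\phi)\in\mathcal B$ form $A$ and $\xi$. Since $A\ge2$, we can define
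\[
\phi'=2(D^2+A)^{-1}D\xi,\qquad\psi'=\xi-\tfrac12D\phi' .
\]
Then $D\psi'=\frac12A\phi'$ and $D\phi'=2(\xi-\psi')$. By elliptic regularity $(\psi,\phi)\mapsto(\psi',\phi')$ is a continuous compact map into $C^0$, and its fixed points are smooth solutions. By Schauder's theorem it suffices to show that it preserves $\mathcal B$.

Put $\eta=\xi-\psi_1$ and $\sigma=\psi-\psi_1$. We claim that pointwise
\begin{equation}\label{eta}
|\eta|\le C(\e+p_1+\delta_1^2),\qquad \W+A\ge1-C(\e+p_1+\delta_1)\quad\mbox{on }\Sr^- .
\end{equation}
Up to errors $C(\e+p_1)$, we may assume at the given point that $\psi_1=\pm\psi_0$ and that $i\omega_0\cdot=m-2q$ on $\Lambda^{0,q}$. Then $\hp=\psi_1+\lp\sigma,i\psi_1\rp i\psi_1+\sigma^{0,2}+O(|\sigma|^2)$. The second and third terms of $\xi$ cancel the two linear terms. This proves the first estimate. For the second, note that when $\hp=\pm\psi_0$ the endomorphism $\W_0+A$ equals $1$ on $\Lambda^{0,1}$ and $2+2m-q$ on $\Lambda^{0,q}$ for $q\ge3$.

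Now $(D^2+A)\phi'=2D\eta+2D\psi_1$. Write $\phi'=\phi_1+\phi_2$ with $\phi_1=2r^2DG\eta$. Since $|\eta|\le C$, Lemma \ref{linear}(3) gives $\|\phi_1\|_\infty\le C[\eta]^{3/4}$. The other part satisfies
\[
(D^2+A)\phi_2=2D\psi_1+(r^{-2}-A)\phi_1 .
\]
Put $\gamma=\sqrt\e+[\eta]^{3/4}$. By Kato's inequality, (\ref{psi1}) and (\ref{eta}),
\[
|\phi_2|\le C\|\phi_2\|_\infty R_1(\e+p_1+\delta_1)+C\gamma\le C(\e+\delta_1)\|\phi_2\|_\infty+C\gamma .
\]
So $\|\phi_2\|_\infty\le C\gamma$. The equation then bounds $(1+r^2D^2)\phi_2$ by $C\gamma$, and Lemma \ref{linear}(3) gives $\|D\phi_2\|_\infty\le C\gamma$. Finally $\psi'-\psi_1=G\eta-\frac12D\phi_2$. Altogether
\[
\|\psi'-\psi_1\|_\infty+\|\phi'\|_\infty\le C\gamma\le C_2\big(\sqrt\e+\delta_1^{3/2}\big).
\]
This is at most $\delta_1$ if $\delta_1=2C_2\sqrt\e$ and $\e$ is small.
\end{proof}

We fix this solution. Let $\nabla^a=\nabla+\frac i2a$, with Dirac operator $D^a$. The corresponding connection on $L$ has curvature $i(\omega_0+da)$. Put
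\[
X=\nabla^a\psi,\quad f=\dist(\psi,\U),\quad s=\lp\nu,\hp\rp,\quad\omega=\omega_{\hp},\quad B=\omega_0+da-\omega .
\]
The failure of $g$ to be K\"ahler-Einstein is measured by
\[
E^2=\|X\|^2+\|f\|^2+\|B\|^2 .
\]
We will show that $\Vol(M,g)-\Vol(M,g_0)\ge cE^2$. We have $dB=-d\omega$ and, by equivariance,
\begin{equation}\label{basic}
|\nu|+|s|\le Cf,\qquad|\nabla^a\hp|+|d\omega|+|df|+|ds|\le C|X| .
\end{equation}

Below, $o(1)$ denotes a quantity bounded by a function of $n$ and $\e$ alone which tends to zero with $\e$. Call a section $T$ \emph{small} if $\|yT\|\le o(1)\|y\|_{H^1}$ for all functions $y$. Call it \emph{negligible} if $\|T\|\le o(1)E$, and write $T\equiv T'$ if $T-T'$ is negligible.

By (\ref{form}), (\ref{psi1}), (\ref{eta}) and Lemma \ref{exist}, the quantities $p_1$, $f$, $\omega-\omega_0$ and $D\phi=2(\eta-\sigma)$ are small. Since $\W\ge-C$, formula (\ref{lich}) applied to $y\theta$ gives, for any spinor $\theta$,
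\[
\|y\nabla\theta\|\le\|yD\theta\|+C\|\theta\|_\infty\|y\|_{H^1}.
\]
Hence $\nabla\phi$ and $|\phi||\nabla\psi|$ are small. It follows that $\nabla a$, $\nabla\zeta$ and $B$ are small.

By (\ref{basic}), the product of $f$ with a small section is negligible. Let $Z=\{f>t_0/2\}$. Since $1_Z\le Cf^2$ and $1_Z\le Cf$, the function $1_Z$ is negligible, and so is its product with any small section. Let $B_0$ be the orthogonal projection of $B$ onto $\su(\omega)$ on $M\setminus Z$, and let $B_0=0$ on $Z$.

\begin{lem}\label{sw}
We have $D^a\psi\equiv0$, $\ \nu\equiv s\hp$ and $B\equiv B_0+\frac{4s}m\,\omega$.
\end{lem}

\begin{proof}
Recall that $\zeta=\phi+\frac i2a\cdot\hp$. Equation (\ref{eq1}) says that
\begin{equation}\label{Dpsi}
D^a\psi=(m+1)\zeta+\tfrac i2a\cdot\nu\equiv(m+1)\zeta .
\end{equation}
In particular $\|\zeta\|\le CE$. Next,
\[
D^a\zeta=D\phi+\tfrac i2a\cdot\zeta-\tfrac14|a|^2\hp+\tfrac i2(da+d^*a)\cdot\hp+O(|a||X|).
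\]
Insert (\ref{eq2}), and use $i\omega\cdot\hp=m\hp$ on $M\setminus Z$. This gives
\begin{equation}\label{Dz}
D^a\zeta\equiv\tfrac i2B\cdot\hp-2\nu+k\,i\hp,
\end{equation}
where the real function $k=\frac12d^*a-2\lp\psi-\psi_1,i\psi_1\rp$ is small.

Let $\tilde\zeta=\beta(f)\zeta$, where $\beta$ is a smooth cutoff equal to $1$ on $[0,t_0/2]$ and to $0$ on $[t_0,\infty)$. Then $\tilde\zeta\equiv\zeta$, $D^a\tilde\zeta\equiv D^a\zeta$ and $\|\tilde\zeta\|_\infty=o(1)$. On the support of $\tilde\zeta$ we have $\hp\in\U$ and $\tilde\zeta\perp\Lambda^{0,1}_{\hp}$. So $\lp e_j\cdot\tilde\zeta,i\hp\rp=0$ everywhere. Taking the divergence, we get
\[
\lp D^a\tilde\zeta,i\hp\rp=\lp\tilde\zeta,iD^a\hp\rp\equiv0 .
\]
On $M\setminus Z$ both $iB\cdot\hp$ and $\nu$ are orthogonal to $i\hp$. Thus (\ref{Dz}) gives $k\equiv0$.

Where $f<2t_0$, apply $D^a$ to the identity $i\omega\cdot\hp=m\hp$. Since $\nabla^a_j\hp\in\mathbb Ri\hp\oplus\Lambda^{0,2}_{\hp}$, we find
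\[
i\,d\omega\cdot\hp=4D^a\hp\quad\mbox{modulo }\Lambda^{0,1}_{\hp}.
\]
Now integrate by parts. Using $dB=-d\omega$ and $i\,d^*B\cdot\hp\perp\tilde\zeta$, we obtain
\begin{align*}
\int\lp\tfrac i2B\cdot\hp-2\nu,D^a\tilde\zeta\rp
&=\int\lp-2D^a\hp-2D^a\nu,\tilde\zeta\rp+O\Big(\int|B||X||\tilde\zeta|\Big)\\
&=-2(m+1)\|\tilde\zeta\|^2+o(1)E^2,
\end{align*}
where the last step is (\ref{Dpsi}). Hence pairing (\ref{Dz}) with $D^a\tilde\zeta$ gives
\[
\|D^a\tilde\zeta\|^2+2(m+1)\|\tilde\zeta\|^2\le o(1)\big(E^2+E\|D^a\tilde\zeta\|\big).
\]
So $\tilde\zeta$ and $D^a\tilde\zeta$ are negligible. Therefore $D^a\psi\equiv0$ and $iB\cdot\hp\equiv4\nu$. On $M\setminus Z$ the left side of the last relation lies in $\mathbb R\hp\oplus\Lambda^{0,2}_{\hp}$, and the right side is normal to $\U$. Comparing components gives the other two statements.
\end{proof}

The form $\omega$ need not be uniformly close to $\omega_0$. On the set where the two differ substantially we need more information about $B_0$. The next lemma says that there $B_0$ is almost a primitive $(1,1)$-form for $\omega_0$ as well.

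\begin{lem}\label{both}
The spinor $|\omega-\omega_0|\,B_0\cdot\psi_0$ is negligible.
\end{lem}

\begin{proof}
Let $p=|\omega-\omega_0|$, which is bounded and small. In this proof Clifford multiplication and Sobolev norms of spinors refer to $g_0$; this changes $B\cdot\psi_0$ by a negligible term. As $ps\equiv0$, it suffices to show that $I=\|pB\cdot\psi_0\|$ is $o(1)E$.

By Lemma \ref{sw} and the formula for the Hodge star of a $(1,1)$-form,
\[
*_0B\equiv*B\equiv\Xi:=-B\wedge\frac{\omega^{m-2}}{(m-2)!}+4s\,\frac{\omega^{m-1}}{(m-1)!}.
\]
By (\ref{basic}), $|d\Xi|\le C(1+|B|)|X|$. Given a spinor $\theta$, define a $1$-form by $y(v)=\lp v\cdot\psi_0,\theta\rp$. Since $\psi_0$ is $g_0$-parallel, $|dy|\le C|\nabla_0\theta|$ and
\[
\int\lp B\cdot\psi_0,D_0\theta\rp\,dV_0=\int\lp dB\cdot\psi_0,\theta\rp\,dV_0+\int dy\wedge*_0B .
\]
Replace $*_0B$ by $\Xi$, integrate by parts, and use that $B$ is small. We get
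\begin{equation}\label{dual}
\Big|\int\lp B\cdot\psi_0,D_0\theta\rp\,dV_0\Big|\le E\big(C\|\theta\|+o(1)\|\theta\|_{H^1}\big).
\end{equation}

Now let $\tau=(1+D_0^2)^{-1}(p^2B\cdot\psi_0)$ and $\theta=D_0\tau$. Since $\W_0\ge-m$ and $p$ is small,
\[
\|\tau\|_{H^1}^2\le CI\|p\tau\|\le o(1)I\|\tau\|_{H^1}.
\]
So $\|\tau\|+\|\theta\|\le o(1)I$. Also $\|\theta\|_{H^1}\le C(\|\theta\|+\|D_0^2\tau\|)\le CI$. By (\ref{dual}),
\[
I^2=\int\lp B\cdot\psi_0,\tau+D_0\theta\rp\,dV_0\le o(1)EI . \qedhere
\]
\end{proof}

The last ingredient is a version of the Hodge-Riemann inequality for two Hermitian forms. For $2$-forms $\omega,\omega'$ put $\omega_t=(1-t)\omega+t\omega'$ and
\[
\Omega(\omega,\omega')=\int_0^1(1-t)\frac{\omega_t^{m-2}}{(m-2)!}\,dt .
\]

\begin{lem}\label{hr}
Let $\omega,\omega'$ be the Hermitian forms of spinors $\hp,\hp'$ in the same fibre of $\U$. Then for all $H\in\su(\omega)$,
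\[
*\big(H\wedge H\wedge\Omega(\omega,\omega')\big)\le-c|H|^2+C|\omega-\omega'|^2|H\cdot\hp'|^2 .
\]
\end{lem}

\begin{proof}
By compactness it suffices to show that the left side is negative when $H\ne0$ and the last term vanishes. In that case $H\in\su(\omega)\cap\su(\omega')$. Regard $\omega,\omega',H$ as skew endomorphisms $J,J',H$. Then $H$ commutes with $J$ and $J'$, and $\tr JH=\tr J'H=0$.

The symmetric endomorphism $Q=JJ'+J'J$ commutes with $J,J',H$. We claim that $JH$ and $J'H$ are traceless on each eigenspace of $Q$. The commutator $[J,J']$ anticommutes with $JH$ and $J'H$, and its square is $Q^2-4$. This proves the claim for eigenvalues other than $\pm2$. On the two remaining eigenspaces $J'=J$ and $J'=-J$ respectively, and the claim follows from $\tr JH=\tr J'H=0$.

For $t\ne\frac12$ the endomorphism $J_t=(1-t)J+tJ'$ is invertible. Its Pfaffian is positive, because $J$ and $J'$ both induce the given orientation. As $J_t^2$ is scalar on each eigenspace of $Q$, the claim gives $\tr J_t^{-1}H=0$. Take the coefficient of $x^2$ in $\Pf(J_t+xH)=\Pf(J_t)\det(1+xJ_t^{-1}H)^{1/2}$. It gives
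\[
*\Big(H\wedge H\wedge\frac{\omega_t^{m-2}}{(m-2)!}\Big)=-\tfrac12\Pf(J_t)\,\tr\big((J_t^{-1}H)^2\big).
\]
This is negative, since $J_t^{-1}H$ is symmetric and nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first use the bound on the scalar curvature. The Lichnerowicz formula for $\nabla^a$ and $S_g\ge-2m$ give
\[
\|D^a\psi\|^2\ge\|X\|^2+\frac12\int\lp i\omega\cdot\psi-m\psi,\psi\rp+\frac12\int\lp iB\cdot\psi,\psi\rp .
\]
By Lemma \ref{sw} the left side is $o(1)E^2$. So is the first integral, since its integrand is bounded by $C(|\nu-s\hp|^2+1_Z)$. In the second we write $\psi=\hp+\nu$, and use $iB\cdot\hp\equiv4s\hp$, $\nu\equiv s\hp$ and $B\cdot\nu\equiv0$. The result is
\begin{equation}\label{one}
\int\lp B,\omega\rp\le-2\|X\|^2-8\|s\|^2+o(1)E^2 .
\end{equation}

Next we compute the volume of $g_0$. Put $\Omega=\Omega(\omega,\omega_0)$ and
\[
\Gamma=\int_0^1\frac{((1-t)\omega+t\omega_0)^{m-1}}{(m-1)!}\,dt .
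\]
Since $\omega_0-\omega=B-da$ and $d\omega_0=0$, we have
\begin{gather*}
\frac{\omega_0^m-\omega^m}{m!}=(B-da)\wedge\Gamma,\qquad
\Gamma=\frac{\omega^{m-1}}{(m-1)!}+(B-da)\wedge\Omega,\\
d\Gamma=d\omega\wedge\Omega=-dB\wedge\Omega .
\end{gather*}
Two integrations by parts give $\int da\wedge\Gamma=-\int da\wedge B\wedge\Omega+\int a\wedge B\wedge d\Omega$. Therefore
\[
\Vol(M,g_0)-\int\frac{\omega^m}{m!}=\int B\wedge\frac{\omega^{m-1}}{(m-1)!}+\int B\wedge B\wedge\Omega-\int a\wedge B\wedge d\Omega .
\]
Here $|\Omega|\le C$, $|d\Omega|\le C|X|$ and $\|a\|_\infty=o(1)$. Moreover $\omega$ is a Hermitian form for $g$ on $M\setminus Z$, and $1_Z$ is negligible. So
\begin{equation}\label{two}
\Vol(M,g_0)-\Vol(M,g)=\int\lp B,\omega\rp+\int B\wedge B\wedge\Omega+o(1)E^2 .
\end{equation}

In the quadratic term substitute $B\equiv B_0+\frac{4s}m\omega$. As $s|\omega-\omega_0|\equiv0$, we may replace $\Omega$ by $\frac12\omega^{m-2}/(m-2)!$ in the terms containing $s$. The cross term then vanishes because $B_0$ is primitive. To the term quadratic in $B_0$ we apply Lemma \ref{hr} with $\hp'=\psi_0$, whose Hermitian form for $g$ is $\omega_0+O(\e)$, and then Lemma \ref{both}. This gives
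\begin{equation}\label{three}
\int B\wedge B\wedge\Omega\le\frac{8(m-1)}m\|s\|^2-c\|B_0\|^2+o(1)E^2 .
\end{equation}

Combining (\ref{one}), (\ref{two}) and (\ref{three}), we get
\[
\Vol(M,g)-\Vol(M,g_0)\ge2\|X\|^2+\frac8m\|s\|^2+c\|B_0\|^2-o(1)E^2 .
\]
By Lemma \ref{sw}, $E^2\le C(\|X\|^2+\|s\|^2+\|B_0\|^2)$. So for $\e$ below a dimensional constant,
\begin{equation}\label{final}
\Vol(M,g)-\Vol(M,g_0)\ge cE^2\ge0 .
\end{equation}

If the volumes are equal, then $E=0$. Thus $\psi$ is a $\nabla^a$-parallel unit pure spinor, and $\omega_0+da=\omega$. Hence $g$ is K\"ahler with K\"ahler form $\omega$, and $\psi$ identifies $L$ with the anticanonical bundle, connections included. The Ricci form of $g$ is therefore $-(\omega_0+da)=-\omega$. Conversely, if $g$ is K\"ahler-Einstein with $S_g=S_{g_0}$, we can exchange the roles of $g$ and $g_0$, so the volumes are equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{yam}]
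Normalize $S_{g_0}=-n$, and let $g$ be $\e$-close to $g_0$. If $\min S_g<-ne^{\e}$, the inequality follows from $\Vol(M,g)^{2/n}\ge e^{-\e}\Vol(M,g_0)^{2/n}$. Otherwise Theorem \ref{kahler} shows that $\min S_g=-n+O(\e)$. Rescale $g$ so that $\min S_g=-n$. The new metric is $C\e$-close to $g_0$, and Theorem \ref{main} applies.
\end{proof}

\section{Examples and remarks}

\noindent{\bf Example 1.} Let $M\subset\mathbb{CP}^4$ be a smooth hypersurface of degree $d\ge5$. By the theorems of Aubin and Yau it has a K\"ahler-Einstein metric, which is Ricci flat for $d=5$ and has negative scalar curvature for $d>5$. Being a simply connected $6$-manifold, it also has a metric of positive scalar curvature \cite{GL}. Taking products with Riemann surfaces, we see that some bound on the distance from $g$ to $g_0$ is necessary in Theorems \ref{main} and \ref{flat}, in every even dimension $n\ge6$. On the other hand a single constant $\e_6$ serves for all degrees and all smooth hypersurfaces, including those arbitrarily near a singular one.

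\medskip
\noindent{\bf Example 2.} Krishna \cite{Kr} has found a K\"ahler-Einstein threefold with negative scalar curvature whose infinitesimal Einstein deformations are not all integrable. The local theorems of \cite{DWW2} do not cover it, but Theorem \ref{main} does. Deformation theory plays no role in our proof, since (\ref{final}) does not compare $g$ with a nearby Einstein metric.

\medskip
\noindent{\bf Example 3.} Theorem \ref{parallel} does not require that a metric of special holonomy be known to exist. Let $\varphi$ be a $G_2$ structure on a $7$-manifold $M$, with metric $g$. Suppose that $\varphi$ and $*\varphi$ each lie within a sufficiently small universal $C^0$ distance of a closed form. On $M\times S^1$ we get a unit spinor with stabilizer ${\rm Spin}(7)$. By invariance, its projection $\Pi$ is a constant linear combination of $1$, the volume form and the self-dual form $dt\wedge\varphi+*\varphi$. So Lemma \ref{closed} applies. We conclude that either $S_g$ is negative somewhere, or the holonomy of $g$ is contained in $G_2$.

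\medskip
\noindent{\bf Remark.} For positive scalar curvature the natural analogue of (\ref{comp}) has the volume inequality reversed. It fails in every neighborhood of the K\"ahler-Einstein metric on $S^2\times S^2$, as one sees by changing the radii of the factors. Theorem \ref{kahler} still applies in this case.

\medskip
We have not computed $\e_n$. Also, the proofs use the pointwise lower bound for $S_g$ through the maximum principle. For this reason Corollary \ref{yam} controls the Yamabe constant of a conformal class when its metric of constant scalar curvature is close to $g_0$, but not when only some other representative is. This leaves the following problem open.

\medskip
\noindent{\bf Question:} Is there a constant $\e_n>0$ such that every compact K\"ahler-Einstein metric $g_0$ with nonpositive scalar curvature maximizes the Yamabe constant among all conformal classes which contain a metric $\e_n$-close to $g_0$?

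\begin{thebibliography}{DWW07}

\bibitem[Ba16]{Ba} R. Bamler, {\em A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016), 325--337.

\bibitem[BCG91]{BCG} G. Besson, G. Courtois, S. Gallot, {\em Volume et entropie minimale des espaces localement sym\'etriques}, Invent. Math. 103 (1991), 417--445.

\bibitem[DK24]{DK} M. Dahl, K. Kr\"oncke, {\em Local and global scalar curvature rigidity of Einstein manifolds}, Math. Ann. 388 (2024).

\bibitem[DWW05]{DWW1} X. Dai, X. Wang, G. Wei, {\em On the stability of Riemannian manifold with parallel spinors}, Invent. Math. 161 (2005), 151--176.

\bibitem[DWW07]{DWW2} X. Dai, X. Wang, G. Wei, {\em On the stability of K\"ahler-Einstein metrics}, arXiv:math/0504527; published as {\em On the variational stability of K\"ahler-Einstein metrics}, Comm. Anal. Geom. 15 (2007).

\bibitem[Gr14]{Gr} M. Gromov, {\em Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014), 1109--1156.

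\bibitem[GL80]{GL} M. Gromov, H. B. Lawson, {\em The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem[Ko83]{Ko} N. Koiso, {\em Einstein metrics and complex structures}, Invent. Math. 73 (1983), 71--106.

\bibitem[Kr26]{Kr} A. Krishna, {\em A negative K\"ahler-Einstein threefold with non-integrable infinitesimal Einstein deformations}, arXiv:2608.13481.

\bibitem[LM89]{LM} H. B. Lawson, M.-L. Michelsohn, {\em Spin geometry}, Princeton University Press, 1989.

\bibitem[Le95]{Le95} C. LeBrun, {\em Einstein metrics and Mostow rigidity}, Math. Res. Lett. 2 (1995), 1--8.

\bibitem[Le96]{Le96} C. LeBrun, {\em Four-manifolds without Einstein metrics}, Math. Res. Lett. 3 (1996), 133--147.

\bibitem[MBO94]{MBO} B. Merriman, J. Bence, S. Osher, {\em Motion of multiple junctions: a level set approach}, J. Comput. Phys. 112 (1994), 334--363.

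\bibitem[Na26]{Na} P.-A. Nagy, {\em Third order Einstein deformations for Kaehler-Einstein metrics}, arXiv:2606.04501.

\bibitem[NS23]{NS} P.-A. Nagy, U. Semmelmann, {\em Second order Einstein deformations}, arXiv:2305.07391.

\bibitem[Pe00]{Pe} J. Petean, {\em The Yamabe invariant of simply connected manifolds}, J. Reine Angew. Math. 523 (2000), 225--231.

\bibitem[SS25]{SS} P. Schwahn, U. Semmelmann, {\em Einstein metrics, their moduli spaces and stability}, arXiv:2507.18463.

\bibitem[Ta94]{Ta} C. Taubes, {\em The Seiberg-Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

\bibitem[Wa91]{Wa} M. Wang, {\em Preserving parallel spinors under metric deformations}, Indiana Univ. Math. J. 40 (1991), 815--844.

\bibitem[Wi94]{Wi} E. Witten, {\em Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994), 769--796.

\bibitem[Yu23]{Yu} W. Yuan, {\em Volume comparison with respect to scalar curvature}, Anal. PDE 16 (2023).

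\end{thebibliography}
\end{document}
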